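\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand\R{{\mathbf R}}
\newcommand\Q{{\mathbf Q}}
\newcommand\Z{{\mathbf Z}}
\newcommand\F{{\mathbf F}}
\newcommand\OO{{\mathcal O}}
\newcommand\p{{\mathfrak p}}
\newcommand\eps{\varepsilon}
\newcommand\gen[2]{\langle #1\rangle_{#2}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Bounded generation in local fields]{Bounded generation and the discretised ring problem in non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a set of integers in a non-archimedean local field which has positive dimension at one small scale. We show that boundedly many sums and products of $A$ fill out, at a comparable scale, a dilate of the ring of integers of a subfield of bounded index. The constants do not depend on the field, which may have any characteristic. This answers a question of Salehi Golsefidy. We also show that subfields are the only obstruction to the Katz--Tao ring conjecture and to Bourgain's projection theorem in such fields. For instance, the ring conjecture holds in $\F_q((t))$ for sets of dimension $\sigma$ exactly when $1/\sigma$ is not an integer.
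\end{abstract}

\maketitle

\section{Introduction}

\subsection{The discretised ring problem}

Let $F$ be a non-archimedean local field, that is, a finite extension of $\Q_p$ or a field $\F_q((t))$ of Laurent series. We write $v:F^\times\to\Z$ for its normalised valuation, $\OO$ for its ring of integers, $\p$ for the maximal ideal, and $q:=|\OO/\p|$. With the metric $q^{-v(x-y)}$, the field $F$ has Hausdorff dimension $1$.

For $A\subset F$ and an integer $l\geq1$, let $lA$ and $A^l$ be the $l$-fold sum set and product set of $A$, and put
$$ \gen Al := lA^l-lA^l. $$
When $x$ denotes a field element, $xA$ is the dilate $\{xa:a\in A\}$. If $A$ is bounded and non-empty, we let $|A|_n$ be the number of cosets of $\p^n$ that meet $A$, and set
$$ h_n(A):=\log_q|A|_n. $$
One can think of $h_n(A)/n$ as the dimension of $A$ at scale $q^{-n}$.

By a \emph{subfield} we always mean a closed subfield $L\subset F$ whose \emph{index} $D=[F:L]$ is finite. We have $D=ef$, where $e$ is the ramification index and $f$ the residue degree of $F/L$. The ring $\OO_L:=L\cap\OO$ has $h_n(\OO_L)=\lceil n/e\rceil/f$ for $n\geq0$, so
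\begin{equation}\label{OL}
n/D\leq h_n(\OO_L)<n/D+1.
\end{equation}
Thus $\OO_L$ is a set of dimension $1/D$ which does not grow under sums and products. The \emph{discretised ring problem} asks whether every set of intermediate dimension that fails to grow comes from such a ring. The related \emph{bounded generation problem} asks whether a set of positive dimension produces a large piece of such a ring after a bounded number of operations.

\subsection{Prior results}

Erd\H{o}s and Volkmann \cite{ev} asked whether $\R$ has a Borel subring of dimension strictly between $0$ and $1$. Edgar and Miller \cite{em} showed that it does not. A discretised form of this statement was conjectured by Katz and Tao \cite{kt} and proved by Bourgain \cite{b03}, who later extended it to a projection theorem \cite{b10}. A short proof of the discretised ring theorem was found by Guth, Katz and Zahl \cite{gkz}, and He \cite{he} treated real matrix algebras.

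For $\Q_p$ the basic results are again due to Bourgain \cite{b08}. Bourgain and Gamburd \cite[Proposition 3.3]{bg} obtained bounded generation in tamely ramified extensions of $\Q_p$, with constants depending on $p$. Salehi Golsefidy \cite[Theorem 1]{sg} proved it in all extensions of $\Q_p$ of degree at most $d$, with constants depending on $d$ but not on $p$, for use in his work on super-approximation. The degree enters through an analysis of the subrings of $\OO$. He also has a result \cite[Theorem 4]{sg} that is independent of the degree, in which $A-A$ is assumed to contain a uniformiser. In \cite[Question 5]{sg} he asked whether bounded generation holds with no restriction on the field, and if not, what one needs to know about the field.

More recently, O'Regan \cite{or} extended Bourgain's projection theorem to division algebras over local fields of characteristic zero, and Shen \cite{shen} obtained projection and Furstenberg set estimates over $\Q_p$.

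In positive characteristic, Bloom and Jones \cite{bj} proved a sum-product estimate for the cardinalities of finite sets. We are not aware of an earlier discretised theorem. One difficulty is that $\F_q((t))$ has uncountably many subfields, of unbounded index, and so there is no base field over which everything of interest is a vector space of bounded dimension.

\subsection{New results}

We solve both problems in every non-archimedean local field. None of the constants $c$, $C$, $\eps$ in the theorems below depends on $F$. The field enters only through a lower bound on the range of scales, which we express in terms of
$$ w:=\begin{cases} 0 & \text{if $F$ has positive characteristic},\\ v(p\,e_F) & \text{if $F\supset\Q_p$, where $e_F:=v(p)$}.\end{cases} $$

We begin with bounded generation.

\begin{theorem}[Bounded generation]\label{gen-thm}
For all $0<\kappa,\eps\leq1$ there is an integer $C$ with the following property. Let $A\subset\OO$ contain $0$ and $1$, and suppose that $|A|_N\geq q^{\kappa N}$ for some integer $N\geq\max(2/\kappa,w)$. Then there are an integer $n$ with $N/\eps\leq n\leq CN$ and a subfield $L$ of index at most $2/\kappa$ such that
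\begin{itemize}
\item[(i)] (Containment) $A\subset\OO_L+\p^n$;
\item[(ii)] (Generation) $L\cap\p^{\lceil\eps n\rceil}\subset\gen AC+\p^n$.
\end{itemize}
\end{theorem}

Taken together, (i) and (ii) say that modulo $\p^n$ the set $\gen AC$ already contains all of $\gen Al\cap\p^{\lceil\eps n\rceil}$, for every $l$. In Section \ref{special-sec} we deduce the answer to Salehi Golsefidy's question. His theorem holds with constants independent of the field as soon as $N\geq w$, and it is false without some such lower bound on $N$.

Next we classify the counterexamples to the Katz--Tao ring conjecture, with polynomial bounds.

\begin{theorem}[Discretised ring theorem]\label{ring-thm}
For every $0<\sigma<1$ there are $c,C>0$ with the following property. Let $q^{1+w}\leq K\leq q^{cN}$, and let $A\subset\OO$ satisfy
$$ |A|_i\geq K^{-1}q^{\sigma i}\quad(0\leq i\leq N),\qquad |A+A|_N,\ |A\cdot A|_N\leq Kq^{\sigma N}. $$
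Then there are a subfield $L$ of index exactly $1/\sigma$ and an element $b\in A$ such that $A$ is covered by $K^C$ translates of $b\OO_L+\p^N$.
\end{theorem}

Conversely, by \eqref{OL}, the ring of integers of a subfield of index $1/\sigma$ satisfies the two displayed bounds with $K=q$.

For $\theta\in F$ let $\pi_\theta:F^2\to F$ be the projection $\pi_\theta(x,y):=x+\theta y$. If $V\subset F$ is a vector space over a subfield $L$, then $\pi_\theta(V\times V)=V$ for all $\theta\in L$, so these projections lose half of the dimension. A linear change of coordinates replaces $L$ by an \emph{$L$-line}, by which we mean a set $F\cap g(L\cup\{\infty\})$ with $g\in\mathrm{PGL}_2(F)$. The next theorem shows that $L$-lines are responsible for every such loss.

\begin{theorem}[Discretised projection theorem]\label{proj-thm}
For all $0<\beta\leq\sigma<1$ and $0<\kappa\leq1$ there are $c,C>0$ with the following property. Let $q^{1+w}\leq K\leq q^{cN}$. Let $\mu$ and $\nu$ be Borel probability measures on $\OO\times\OO$ and $\OO$ such that
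\begin{gather*}
\mu(z+\p^i\times\p^i)\leq Kq^{-2\beta i},\qquad \nu(\theta+\p^i)\leq Kq^{-\kappa i},\\
\mu(z+\p^N\times\p^N)\leq Kq^{-2\sigma N}
\end{gather*}
for all $z$, all $\theta$ and $0\leq i\leq N$. Suppose that for each $\theta$ in the support of $\nu$ there is a Borel set $E_\theta\subset\OO\times\OO$ with
$$ \mu(E_\theta)\geq K^{-1},\qquad |\pi_\theta(E_\theta)|_N\leq Kq^{\sigma N}. $$
Then there is a subfield $L$, of index $D$, such that
\begin{itemize}
\item[(i)] (Concentration) the $q^{-cN}$-neighbourhood of some $L$-line has $\nu$-measure at least $K^{-C}$;
\item[(ii)] (Size) $\kappa\leq1/D\leq\sigma$, and in particular $L\neq F$;
\item[(iii)] (Integrality) if $\beta=\sigma$, then $\sigma D$ is an integer.
\end{itemize}
\end{theorem}

The integrality statement leads to an exact bound for exceptional sets. For $0<\sigma<1$ let $\tau_F(\sigma)$ be the largest value of $1/[F:L]$ over the subfields $L$ with $\sigma[F:L]\in\Z$, and put $\tau_F(\sigma):=0$ if there are none. We write $\dim$ for Hausdorff dimension.

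\begin{theorem}[Exceptional projections]\label{dim-thm}
Let $0<\sigma<1$ and $\tau_F(\sigma)<\kappa\leq1$. There is $\eps=\eps(\sigma,\kappa)>0$ such that every Borel set $E\subset F^2$ with $\dim E\geq2\sigma$ satisfies
$$ \dim\{\theta\in F:\dim\pi_\theta(E)<\sigma+\eps\}\leq\kappa. $$
In particular, $\dim\{\theta\in F:\dim\pi_\theta(E)\leq\sigma\}\leq\tau_F(\sigma)$.
\end{theorem}

The last bound is sharp for every $F$ and $\sigma$. Indeed, if $L$ has index $D=1/\tau_F(\sigma)$, one can take $E=V\times V$ with $\dim_LV=\sigma D$.

The proofs are elementary. We never describe the subrings of $\OO$. Instead we show that if $A$ does not grow, then its set of difference quotients is closed, modulo a power of $\p$, under subtraction, multiplication \emph{and} exact division by elements that are not too small. The resulting ring has a principal maximal ideal, and a generator of that ideal produces the subfield.

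\subsection{Organisation of the paper}

Section \ref{sumset-sec} collects the estimates for sum sets that we need. The subfield is constructed in Section \ref{key-sec}, and the four theorems are proved in Section \ref{proof-sec}. Section \ref{special-sec} treats $p$-adic fields and Laurent series fields separately.

\section{Sum set estimates}\label{sumset-sec}

All sets in this section are bounded and non-empty. We have
$$ h_{n+v(y)}(yX)=h_n(X),\qquad 0\leq h_{n+1}(X)-h_n(X)\leq1, $$
so a dilation by $y\neq0$ changes $h_n$ by at most $|v(y)|$. If $0,1\in A$, then the sets $\gen Al$ increase with $l$, and any bounded number of sums, differences and products of them lies in $\gen A{l'}$ for some bounded $l'$. We use these facts freely.

\begin{lemma}[Stacking scales]\label{stack}
Let $i\leq n$. If $Y$ lies in a coset of $\p^i$, then
\begin{equation}\label{stack1}
h_n(X+Y)\geq h_i(X)+h_n(Y).
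\end{equation}
In particular, if $Y\subset\OO$ and $v(y)\leq n$, then
\begin{equation}\label{stack2}
h_n(X+yY)\geq h_{v(y)}(X)+h_{n-v(y)}(Y).
\end{equation}
If $X\subset\OO$, $v(y)>0$ and $0\leq n\leq Jv(y)$, then
\begin{equation}\label{stack3}
h_n(X+yX+\dots+y^JX)\geq\Big(\frac n{v(y)}-1\Big)h_{v(y)}(X).
\end{equation}
\end{lemma}

\begin{proof}
Translates of $Y$ by elements that are distinct modulo $\p^i$ lie in distinct cosets of $\p^i$. This gives \eqref{stack1}, and hence \eqref{stack2}. For \eqref{stack3}, apply \eqref{stack2} a total of $\lfloor n/v(y)\rfloor$ times.
\end{proof}

\begin{lemma}[Pl\"unnecke--Ruzsa estimates]\label{ruzsa}
Let $X,Y,Z$ be finite subsets of an abelian group. Then $|X+Z|\,|Y|\leq|X+Y|\,|Y+Z|$, and $X$ is covered by at most $|X+Y|/|Y|$ translates of $Y-Y$. If $|X+X|\leq K|X|$, then $|lX-l'X|\leq K^{l+l'}|X|$ for all $l,l'\geq0$.
\end{lemma}

\begin{proof}
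See \cite{ruzsa} and \cite[Chapters 2 and 6]{tv}.
\end{proof}

We refer to the first two statements as the triangle inequality and the covering lemma. We apply them to subsets of $F$ by passing to $F/\p^N$. When a parameter $K\geq2$ is given, $a\lesssim b$ means $a\leq K^{O(1)}b$, and $a\approx b$ means $a\lesssim b\lesssim a$.

\begin{lemma}[Balog--Szemer\'edi--Gowers theorem]\label{bsg}
Let $U,W$ be finite subsets of an abelian group, and let $G\subset U\times W$. Suppose that $|G|\gtrsim H^2$, and that $U$, $W$ and $\{x+y:(x,y)\in G\}$ all have size $\lesssim H$. Then there are $U'\subset U$ and $W'\subset W$ with $|U'+W'|\lesssim H$ and $|G\cap(U'\times W')|\gtrsim H^2$.
\end{lemma}

\begin{proof}
The usual statement \cite[Theorem 2.29]{tv} gives $|U'|,|W'|\gtrsim H$ in place of the last conclusion. We apply it twice. First delete the vertices of $U$ whose degree is less than half the average. The usual statement and the triangle inequality give a set $U'$ of remaining vertices with $|U'|\gtrsim H$ and $|U'+U'|\lesssim H$. The graph $G':=G\cap(U'\times W)$ has $\gtrsim H^2$ edges. Now delete the vertices of $W$ whose degree in $G'$ is less than half the average. A second application gives $U''\subset U'$ and a set $W'$ of remaining vertices, both of size $\gtrsim H$, with $|U''+W'|\lesssim H$. Then $|G\cap(U'\times W')|\gtrsim H^2$, and $|U'+W'|\lesssim H$ by the triangle inequality through $U''$.
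\end{proof}

Fix $N$, and let $X,\Lambda\subset\OO$ with $0,1\in\Lambda$. For $k\geq1$, call $X$ \emph{$(\Lambda,k)$-stable} if
$$ h_N(X+\lambda X)\leq h_N(X)+k\qquad\text{for all }\lambda\in\Lambda. $$
Taking $\lambda=1$ and using \eqref{stack1}, we see that such a set is evenly spread:
\begin{equation}\label{spread}
|X\cap(x+\p^i)|_N\leq q^{k-h_i(X)}|X|_N\qquad(x\in X,\ 0\leq i\leq N).
\end{equation}

The next lemma is the argument of \cite[Proposition 3.3]{bkt}.

\begin{lemma}[Sums of dilates]\label{dilates}
If $X$ is $(\Lambda,k)$-stable and $\lambda_1,\dots,\lambda_r\in\gen\Lambda l$, then
$$ h_N(\lambda_1X+\dots+\lambda_rX)\leq h_N(X)+O_{l,r}(k). $$
In particular, $X$ is $(\gen\Lambda l,O_l(k))$-stable.
\end{lemma}

\begin{proof}
Work in $\OO/\p^N$, and put $K:=q^k$. Call $\lambda$ \emph{$M$-good} if $\lambda X$ is covered by $M$ translates of $X-X$. By Lemma \ref{ruzsa}, each element of $\Lambda$ is $K$-good, and $2X-2X$ is covered by $K^5$ translates of $X-X$. If $\lambda$ and $\lambda'$ are $M$-good, then $(\lambda\pm\lambda')X$ and $\lambda\lambda'X$ are covered by $M^3$ translates of $2X-2X$, so $\lambda\pm\lambda'$ and $\lambda\lambda'$ are $K^5M^3$-good. Hence the sum of dilates is covered by $K^{O_{l,r}(1)}$ translates of $rX-rX$, and Lemma \ref{ruzsa} finishes the proof.
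\end{proof}

The following is a discretised version of the count in \cite[Proposition 3.1(ii)]{tao}.

\begin{lemma}[Size of the stabiliser]\label{size}
Let $\beta>0$. If $X$ is $(\Lambda,k)$-stable and $h_i(X)\geq\beta i-k$ for $0\leq i\leq N$, then $h_N(\Lambda)\leq h_N(X)+O_\beta(k)$.
\end{lemma}

\begin{proof}
Put $K:=q^k$ and $j:=\lceil4k/\beta\rceil$. We may assume that $j\leq N$, since $h_N(\Lambda)\leq N$. We may also assume that the elements of $X$ are distinct modulo $\p^N$. For each $\lambda\in\Lambda$, Cauchy--Schwarz gives at least $|X|^3/K$ solutions in $X$ to
$$ \lambda(x_1-x_2)\equiv x_3-x_4\pmod{\p^N}. $$
By \eqref{spread}, at most $|X|^3/K^2$ of them have $v(x_1-x_2)\geq j$. Each of the other solutions, of which there are at least $|X|^3/2K$, determines $\lambda$ modulo $\p^{N-j}$. So $|\Lambda|_{N-j}\leq2K|X|$, and the claim follows.
\end{proof}

Finally, we show that a few dilates of a set of positive dimension cover an ideal. The use of random multipliers for such a purpose goes back to \cite{em}.

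\begin{lemma}[Random dilates]\label{random}
Let $L$ be a subfield, let $1\leq m<n$, and let $B\subset\OO_L$ satisfy $h_i(B)\geq\beta i$ for $m\leq i\leq n$, where $\beta>0$. Then there are $x_1,\dots,x_J\in\OO_L$, with $J\leq\lceil3/\beta\rceil\lceil\log_2(n/m)\rceil$, such that
$$ L\cap\p^m\subset x_1(B-B)+\dots+x_J(B-B)+\p^n. $$
\end{lemma}

\begin{proof}
Let $S:=\OO_L/(L\cap\p^n)$, and let $S_i$ be the image of $L\cap\p^i$ in $S$. Define the \emph{level} of an additive character $\chi$ of $S$ to be the least $i\geq0$ such that $\chi$ is trivial on $S_i$.

Let $i$ be one of the numbers $m,2m,4m,\dots$ that are less than $n$. Let $b,b'$ be independent uniform elements of a set of representatives of $B$ modulo $\p^i$. For $x\in S$ the number $\mathbf E_{b,b'}\chi(x(b-b'))$ lies in $[0,1]$. Its mean over $x\in S$ is the probability that $\chi$ is trivial on $(b-b')S$. If $\chi$ has level greater than $i$, this happens only when $b=b'$, so the mean is at most $q^{-\beta i}$.

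For each such $i$ take $\lceil3/\beta\rceil$ independent copies of $b-b'$, and multiply each by its own uniformly random element of $S$. Let $\rho$ be the law of the sum of all these terms, given the multipliers. Its Fourier coefficients $\hat\rho(\chi)$ are non-negative. There are at most $q^{2i}$ characters with level in $(i,2i]$, so
$$ \mathbf E\sum_{\chi\text{ of level}>m}\hat\rho(\chi)\leq\sum_iq^{2i}q^{-3i}<1. $$
Fix multipliers for which the inner sum is less than $1$. If $z\in S_m$, then $\chi(z)=1$ for all characters of level at most $m$, and these contribute at least $1$ to $|S|\rho(z)=\sum_\chi\hat\rho(\chi)\overline{\chi(z)}$. Hence $\rho(z)>0$.
\end{proof}

\section{The key proposition}\label{key-sec}

By \eqref{stack2}, adding a suitable dilate of $B$ to $B$ gives a set with $h_u$ at least $h_j(B)+h_{u-j}(B)$. We now show that if sums and products cannot improve on this by $h_m(B)$, then the difference quotients of $B$ describe a subfield.

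\begin{proposition}[Construction of the subfield]\label{key}
Let $m\geq\max(1,w)$ and $u\geq8m$ be integers. Let $B\subset\OO$ contain $0$ and $1$, and suppose that $h_m(B)>1$ and
\begin{equation}\label{nogrowth}
h_u(\gen B9)<h_m(B)+h_j(B)+h_{u-j}(B)\qquad(0\leq j\leq3m).
\end{equation}
Define
\begin{equation}\label{Qdef}
Q:=\OO\cap\{d'/d:\ d,d'\in B-B,\ v(d)<m\},\qquad S:=Q+\p^{u-4m}.
\end{equation}
\begin{itemize}
\item[(i)] (Simplification of quotients) If $d,d'\in4B^2-4B^2$, $v(d)\leq3m$ and $d'/d\in\OO$, then $d'/d\in S$.
\item[(ii)] (Ring structure) $S$ is a ring, and $B\subset B-B\subset Q$.
\item[(iii)] (Principal maximal ideal) There is $s\in Q$ with $0<v(s)<m$ such that $S\cap\p=sS+\p^{u-4m}$.
\item[(iv)] (Subfield) There is a subfield $L$ with $Q+\p^{u-5m}=\OO_L+\p^{u-5m}$.
\end{itemize}
\end{proposition}

\begin{remark}
The dichotomy behind (i), that an element outside the quotient set forces growth, comes from the finite field theory \cite{bkt}, \cite{garaev}. It was adapted to the real discretised setting in \cite{gkz}, where small denominators are removed as in \eqref{Qdef}. In an ultrametric field it gives an exact ring, and we use it for division as well.
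\end{remark}

\begin{proof}
Put $n:=u-4m$, so that $n\geq4m$.

We start with (i). Let $x:=d'/d$ and $j:=v(d)$, and suppose that $x\notin S$. Consider the elements $xb+b'$, where $b$ runs over representatives of $B$ modulo $\p^m$, and $b'$ over representatives of $B$ modulo $\p^{u-j}$. These are distinct modulo $\p^{u-j}$. Indeed, a congruence $xb_1+b_1'\equiv xb_2+b_2'$ with $b_1\neq b_2$ would give
$$ x-\frac{b_2'-b_1'}{b_1-b_2}\in\p^{u-j-m}\subset\p^n, $$
and the fraction would then lie in $Q$. Hence
$$ h_{u-j}(xB+B)\geq h_m(B)+h_{u-j}(B). $$
The set $B+d(xB+B)=B+d'B+dB$ is contained in $\gen B9$. By \eqref{stack2} we obtain $h_u(\gen B9)\geq h_j(B)+h_m(B)+h_{u-j}(B)$, contrary to \eqref{nogrowth}.

Differences and products of two elements of $Q$ have the form required in (i), with denominators of valuation less than $2m$. So $S$ is a ring. Taking $d=1-0$ in \eqref{Qdef} gives the rest of (ii).

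Now we prove (iii). Since $h_m(B)>1$, two elements of $B$ are congruent modulo $\p$ but not modulo $\p^m$. So if $s\in Q$ has the least positive valuation, then $e:=v(s)<m$. Write $s=d_1'/d_1$ as in \eqref{Qdef}, and note that $v(d_1')<2m$. If $y=d_2'/d_2$ lies in $Q\cap\p$, then $y/s=d_2'd_1/(d_2d_1')$ lies in $\OO$, and its denominator has valuation less than $3m$. By (i) we have $y/s\in S$. This proves (iii).

It remains to prove (iv). The image of $S$ in $\OO/\p$ is a finite field. Let $T\subset\OO$ be the set of its Teichm\"uller representatives. These are limits of powers of elements of the closed ring $S$, so $T\subset S$. By iterating (iii), we find that
\begin{equation}\label{digits}
S=\Big\{\sum_{i\geq0}\zeta_is^i:\zeta_i\in T\Big\}+\p^n.
\end{equation}
If $F$ has positive characteristic, then $T$ is a field, and we take $L:=T((s))$.

Suppose instead that $F\supset\Q_p$. Let $\OO_0=\Z_p[T]$ be the ring of integers of the unramified extension $\Q_p(T)$, so that $S=\OO_0[s]+\p^n$. We have $p\in S$ and $v(p)=e_F\leq w<n$. So \eqref{digits} shows that $e_F=ee_0$ for an integer $e_0$, and that $p$ has leading term $\zeta s^{e_0}$ with $\zeta\in T\setminus\{0\}$. The leading term of any element of $S\setminus\p^n$ can therefore be removed by subtracting some $\zeta'p^ls^i$ with $\zeta'\in T$ and $0\leq i<e_0$. Doing this repeatedly to $s^{e_0}$, we obtain a polynomial
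$$ P(X)=X^{e_0}-\sum_{0\leq i<e_0}a_iX^i,\qquad a_i\in\OO_0, $$
with $P(s)\in\p^n$. The non-zero terms $a_is^i$ have distinct valuations modulo $e_F$, and their sum has valuation $e_F$. Hence $v(a_0)=e_F$ and $p$ divides every $a_i$, that is, $P$ is an Eisenstein polynomial. The non-zero terms of $P'(s)$ also have distinct valuations, so
$$ v(P'(s))\leq v(e_0s^{e_0-1})\leq w. $$
Since $n>2w$, Hensel's lemma gives a root $s'\in\OO$ of $P$ with $s'\equiv s\pmod{\p^{n-w}}$. The field $L:=\Q_p(T,s')$ has ring of integers $\OO_0[s']$. As $n-w\geq u-5m$, the claim (iv) follows.
\end{proof}

\section{Proofs of theorems}\label{proof-sec}

\subsection{Proof of Theorem \ref{gen-thm}}

Fix an integer $R\geq10/\kappa$ so large that
\begin{equation}\label{Rchoice}
\lceil9/\kappa\rceil\lceil\log_2R\rceil+1\leq\eps R/2.
\end{equation}
Implied constants in this proof depend only on $\kappa$ and $R$.

Since $h_N(A)\geq\kappa N$, two elements of $A$ are congruent modulo $\p^{\lceil\kappa N\rceil-1}$ but not modulo $\p^N$. As $\kappa N\geq2$, their difference $z$ satisfies $\kappa N/2\leq v(z)<N$.

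We first find a scale at which growth stops. For $l\geq0$ put $N_l:=R^{2l}N$, and let $y_l$ be a power of $z$ with $N_l\leq v(y_l)<N_l+N$. Starting from $A_0:=A$, define
$$ B_l:=A_l+y_lA_l+\dots+y_l^{R^2}A_l,\qquad A_{l+1}:=\gen{B_l}9,\qquad \sigma_l:=\frac{h_{N_l}(A_l)}{N_l+N}. $$
By \eqref{stack3},
\begin{equation}\label{linear}
h_i(B_l)\geq\sigma_li-N_l\qquad(0\leq i\leq N_{l+1}).
\end{equation}
We have $\sigma_0\geq\kappa/2$, and $\sigma_l\leq1$ for all $l$. Let $l$ be the first index for which $\sigma_{l+1}<\sigma_l+1/(R^2+1)$. Then $l\leq R^2+1$ and $\sigma_l\geq\kappa/2$. Put
$$ B:=B_l,\qquad m:=RN_l,\qquad u:=R^2N_l. $$
The exponents of $z$ in $y_0,\dots,y_l$ are bounded, so $A\subset B\subset\gen A{O(1)}$. Moreover
$$ h_u(\gen B9)=\sigma_{l+1}(u+N)<\Big(\sigma_l+\frac1{R^2+1}\Big)(R^2+1)N_l\leq\sigma_lu+2N_l. $$
On the other hand, by \eqref{linear} and the bound $\sigma_lR\geq5$, the right-hand side of \eqref{nogrowth} is at least
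$$ \sigma_l(u+m)-3N_l\geq\sigma_lu+2N_l. $$
Also $m\geq N\geq w$ and $h_m(B)\geq h_N(A)\geq2$. So Proposition \ref{key} applies. With $n:=u-5m$, it gives a subfield $L$ such that
$$ A\subset B\subset Q+\p^n=\OO_L+\p^n. $$
This is (i). We have $Rm/2\leq n\leq Rm$, so $N/\eps\leq n=O(N)$. By \eqref{OL}, we also have $\kappa N\leq N/[F:L]+1$, and hence $[F:L]\leq2/\kappa$.

We turn to (ii). By \eqref{linear}, we have $h_i(B)\geq\kappa i/3$ for $m\leq i\leq n$. Apply Lemma \ref{random} to a subset of $\OO_L$ that agrees with $B$ modulo $\p^n$, and replace each multiplier by a congruent element $d_j'/d_j$ of $Q$. This gives
$$ L\cap\p^m\subset\sum_{j=1}^J\frac{d_j'}{d_j}(B-B)+\p^n, $$
where $(J+1)m\leq\eps n$ by \eqref{Rchoice}. Multiply by $d:=d_1\cdots d_J$. The right-hand side is then contained in $\gen A{O(1)}+\p^n$. The element $d$ is congruent modulo $\p^n$ to an element of $\OO_L$ of valuation less than $Jm$. So, modulo $\p^n$, the left-hand side then contains $L\cap\p^{(J+1)m}$. This proves (ii).

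\subsection{Proof of Theorem \ref{ring-thm}}\label{ring-sec}

Write $K=q^k$ and $H:=q^{\sigma N}$. Implied constants depend only on $\sigma$. For bounded sets $X,Y\subset F$, write $X\sim Y$ if
$$ |X|_N\approx|Y|_N\approx|X+Y|_N\approx H. $$
This relation is symmetric, and it is transitive by the triangle inequality, provided that we use transitivity a bounded number of times. It is preserved when both sets are dilated by an element $y$ with $|v(y)|=O(k)$. If $X\sim X$ and $Y\sim Y$, and the images of $X$ and $Y$ in $F/\p^N$ share $\gtrsim H$ elements, then $X\sim Y$, since both sets are related to the common part.

We may assume that the elements of $A$ are distinct modulo $\p^N$. By hypothesis $A\sim A$. By \eqref{spread}, each coset of $\p^i$ with $0\leq i\leq N$ contains a proportion $\lesssim q^{-\sigma i}$ of $A$. In particular, at least half of the elements $a\in A$ have $v(a)=O(k)$. For these $a$ we have $|aA|_N\approx H$, and all the sets $aA$ lie in $A\cdot A$. By Cauchy--Schwarz, one of them shares $\gtrsim H$ residues modulo $\p^N$ with each of $\gtrsim H$ of them.

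We therefore have a set $A'\subset A$ of $\gtrsim H$ elements, all of valuation $O(k)$, such that $aA\sim a'A$ for all $a,a'\in A'$. Let $b\in A'$ have the least valuation, and put $\Lambda:=b^{-1}A'\cup\{0\}$. Then $0,1\in\Lambda\subset\OO$, the set $A$ is $(\Lambda,O(k))$-stable, and
$$ h_i(\Lambda)\geq h_i(A')\geq\sigma i-O(k)\qquad(0\leq i\leq N). $$
By Lemmas \ref{dilates} and \ref{size}, we have $h_N(\gen\Lambda9)\leq\sigma N+O(k)$.

Put $m:=\lceil C_0k\rceil$, with $C_0$ large in terms of $\sigma$. If $c$ is small enough, the hypotheses of Proposition \ref{key} now hold with $B=\Lambda$ and $u=N$. We obtain a subfield $L$, of index $D$ say, with
$$ \Lambda\subset Q,\qquad Q+\p^{N-5m}=\OO_L+\p^{N-5m}. $$
For $d'/d\in Q$ as in \eqref{Qdef}, Lemma \ref{dilates} gives
$$ h_N\big(A+(d'/d)A\big)\leq h_N(dA+d'A)+m\leq h_N(A)+O(k). $$
So $A$ is $(Q,O(k))$-stable, and $h_N(Q)\leq\sigma N+O(k)$ by Lemma \ref{size}. The reverse inequality holds because $\Lambda\subset Q$. By \eqref{OL}, we conclude that $1/D=\sigma+O(c)$. The numbers $1/D$ do not accumulate at $\sigma$, so $D=1/\sigma$ if $c$ is small enough.

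Finally, by the covering lemma, $A$ is covered by $K^{O(1)}$ translates of $A'-A'+\p^N$. This set lies in $b\OO_L+\p^{N-5m}$, which is covered by $q^{5m}=K^{O(1)}$ translates of $b\OO_L+\p^N$. The theorem follows.

\medskip

For the projection theorem we need to understand sets that are stable under a much thinner set of multipliers.

\begin{proposition}[Stable sets]\label{stable}
For all $0<\beta\leq\sigma<1$ and $0<\kappa\leq1$ there is $c_0>0$ with the following property. Let $1+w\leq k\leq c_0N$, and let $X$ be $(\Lambda,k)$-stable. Suppose that $h_N(X)\leq\sigma N+k$, and that
$$ h_i(X)\geq\beta i-k,\qquad h_i(\Lambda)\geq\kappa i-k\qquad(0\leq i\leq N). $$
Then $\Lambda\subset\OO_L+\p^n$ for some $n\geq c_0N$ and some subfield $L$ whose index $D$ satisfies $\kappa\leq1/D\leq\sigma$. If $\beta=\sigma$, then in addition $\sigma D\in\Z$.
\end{proposition}

\begin{proof}
Let $\gamma>0$ be small in terms of $\sigma$ and $\kappa$. Let $C$ be the constant of Theorem \ref{gen-thm} for the parameters $\kappa/2$ and $\gamma$. We choose $c_0$ last. Apply that theorem to $\Lambda$ at the scale $\lfloor\gamma N/C\rfloor$. We obtain an integer $n$ with $\gamma N/2C\leq n\leq\gamma N$ and a subfield $L$ of index $D\leq4/\kappa$ such that
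$$ \Lambda\subset\OO_L+\p^n,\qquad I:=L\cap\p^{\lceil\gamma n\rceil}\subset\Lambda'+\p^n,\qquad\text{where }\Lambda':=\gen\Lambda C. $$
By taking $c_0$ small, we can ensure that every quantity of size $O_{\beta,\kappa,\gamma}(k)$ below is at most $\gamma n$. There are boundedly many possible values of $D$. So it is enough to prove each of the three assertions about $D$ up to an error $O(\gamma)$, and then to take $\gamma$ small.

First, \eqref{OL} gives $\kappa n-k\leq n/D+1$, so $\kappa\leq1/D+O(\gamma)$.

Write $I=y_0\OO_L$, where $\gamma n\leq v(y_0)\leq2\gamma n$. Then $h_n(\Lambda')\geq(1-2\gamma)n/D$. The set $\Lambda'$ has an element of valuation $v(y_0)$, and a bounded power $y$ of this element satisfies
$$ n\leq v(y)\leq(1+2\gamma)n. $$
By \eqref{stack3}, we have $h_N(\gen\Lambda l)\geq(1-O(\gamma))N/D$ for some $l=O_{\kappa,\gamma}(1)$. Lemmas \ref{dilates} and \ref{size} now give $1/D\leq\sigma+O(\gamma)$.

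Suppose finally that $\beta=\sigma$. We will compare $X$ with an $\OO_L$-module. Put $r:=\lceil(D+2)/\gamma\rceil$, and let $Z=\lambda_1X+\dots+\lambda_rX$ with $\lambda_j\in\Lambda'$. By \eqref{stack2} and Lemma \ref{dilates},
$$ h_n(Z)+\sigma(N-v(y))-k\leq h_N(Z+yX)\leq\sigma N+O_{\kappa,\gamma}(k). $$
Hence $|Z|_n\leq M:=q^{(\sigma+3\gamma)n}$. As $|Z|_n$ depends only on the $\lambda_j$ modulo $\p^n$, the same bound holds for $\lambda_1,\dots,\lambda_r\in I$.

We may assume that the elements of $X$ are distinct modulo $\p^N$. Choose $x_j,x_j'\in X$ and $\lambda_j\in I$ for $1\leq j\leq r$, all independently and uniformly. Let $V$ be the $\OO_L$-submodule of $\OO/\p^n$ generated by the differences $x_j-x_j'$. For fixed $\lambda_j$, the sum $\sum_j\lambda_j(x_j-x_j')$ vanishes modulo $\p^n$ with probability at least $1/M$, by Cauchy--Schwarz. For fixed $x_j,x_j'$, it is uniformly distributed on $y_0V$. Therefore $\mathbf E\,|y_0V|^{-1}\geq1/M$, and so
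$$ \mathbf P(|y_0V|\leq2M)\geq1/2M\geq q^{-2n}. $$
Since $\OO$ is free of rank $D$ over $\OO_L$, every submodule of $\OO/\p^n$ has $D$ generators. So there are at most $q^{Dn}$ submodules. We can thus fix one, still called $V$, with
$$ |y_0V|\leq2M,\qquad \mathbf P(x_1-x_1'\in V)^r\geq q^{-(D+2)n}. $$
Some coset of $V$ then contains a proportion at least $q^{-\gamma n}$ of $X$. Identify $V$ with its preimage in $\OO$. From \eqref{spread}, and the fact that multiplication by $y_0$ on $\OO/\p^n$ has a kernel of size $q^{v(y_0)}$, we obtain
\begin{equation}\label{profile}
h_i(V)\geq\sigma i-2\gamma n\quad(0\leq i\leq n),\qquad h_n(V)\leq\sigma n+6\gamma n.
\end{equation}

Write $D=ef$ as in the introduction. The quotient $(V\cap\p^{je})/(V\cap\p^{(j+1)e})$ is a vector space over the residue field of $L$, which has $q^{1/f}$ elements. Let $r_j$ be its dimension. Multiplication by a uniformiser of $L$ embeds each quotient in the next, so $r_0\leq r_1\leq\cdots$. Hence the function
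$$ \phi(j):=h_{je}(V)-\sigma je=e\sum_{0\leq l<j}\Big(\frac{r_l}D-\sigma\Big) $$
is convex, and $\phi(0)=0$. Put $J:=\lfloor n/e\rfloor$. By \eqref{profile}, the total variation of $\phi$ on $\{0,\dots,J\}$ is
$$ \phi(J)-2\min_{0\leq j\leq J}\phi(j)\leq11\gamma n. $$
As $eJ\geq n/2$, some $l$ has $|r_l/D-\sigma|\leq22\gamma$. This proves the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{proj-thm}}

We reduce to Proposition \ref{stable} by the method of \cite{b10}. Implied constants depend only on $\beta$, $\sigma$ and $\kappa$. We use the notation $K=q^k$, $H=q^{\sigma N}$ and $X\sim Y$ of Section \ref{ring-sec}. Moving the mass of each coset of $\p^N$ to one point of the support in that coset, we may assume that $\nu$ has finite support.

By H\"older's inequality, the mean of $\mu(E_{\theta_1}\cap E_{\theta_2}\cap E_\theta)$ with respect to $\nu\times\nu\times\nu$ is at least $K^{-3}$. For a suitable $j=O(k)$, the triples with two entries congruent modulo $\p^j$ have mass at most $3Kq^{-\kappa j}\leq K^{-3}/2$. So we can fix $\theta_1,\theta_2$ and a set $\Theta_1$ with $\nu(\Theta_1)\gtrsim1$ such that, for each $\theta\in\Theta_1$, the differences between $\theta_1,\theta_2,\theta$ have valuation $O(k)$, and the set $E_\theta':=E_{\theta_1}\cap E_{\theta_2}\cap E_\theta$ has $\mu(E_\theta')\gtrsim1$.

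Let $\mu'$ be the image of $\mu$ under $\Phi:=(\pi_{\theta_1},\pi_{\theta_2})$. This map has integral entries and determinant of valuation $O(k)$, so $\mu'$ satisfies the same bounds as $\mu$ up to factors $K^{O(1)}$. We have
$$ \frac{\theta_2-\theta_1}{\theta_2-\theta}\,\pi_\theta=\pi_{\theta_1}+\rho(\theta)\pi_{\theta_2},\qquad\text{where }\rho(\theta):=\frac{\theta-\theta_1}{\theta_2-\theta}, $$
and $|v(\rho(\theta))|=O(k)$ on $\Theta_1$. Put $U:=\pi_{\theta_1}(E_{\theta_1})+\p^N$ and $W:=\pi_{\theta_2}(E_{\theta_2})+\p^N$. Call a coset of $\p^N\times\p^N$ a \emph{cell}. The set $U\times W$ consists of at most $K^2H^2$ cells.

For $\theta\in\Theta_1$, let $G_\theta$ be the union of the cells that meet $\Phi(E_\theta')$ and have $\mu'$-measure at least $\mu(E_\theta')/2K^2H^2$. Then $\mu'(G_\theta)\gtrsim1$, so $G_\theta$ consists of $\approx H^2$ cells, each of measure $\approx H^{-2}$. Also
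$$ |\{x+\rho(\theta)y:(x,y)\in G_\theta\}|_N\lesssim H. $$
Apply Lemma \ref{bsg} to the images modulo $\p^N$ of $U$, of $\rho(\theta)W$ and of the graph $\{(x,\rho(\theta)y):(x,y)\in G_\theta\}$. Dilation by $\rho(\theta)^{\pm1}$ changes all counts by factors $K^{O(1)}$. So we obtain sets $U_\theta\subset U$ and $W_\theta\subset W$, both unions of cosets of $\p^N$, with
\begin{equation}\label{rect}
U_\theta\sim\rho(\theta)W_\theta,\qquad\mu'(U_\theta\times W_\theta)\gtrsim1.
\end{equation}

By Cauchy--Schwarz, there are $\theta_3\in\Theta_1$ and $\Theta_2\subset\Theta_1$ with $\nu(\Theta_2)\gtrsim1$ such that $U_\theta\times W_\theta$ and $U_{\theta_3}\times W_{\theta_3}$ share $\gtrsim H^2$ cells for all $\theta\in\Theta_2$. Put $X:=W_{\theta_3}$. For $\theta\in\Theta_2$ we then have
$$ \rho(\theta)X\sim\rho(\theta)W_\theta\sim U_\theta\sim U_{\theta_3}\sim\rho(\theta_3)X. $$
Thus $X\sim\lambda(\theta)X$, where $\lambda(\theta)$ is either $\rho(\theta)/\rho(\theta_3)$ or its reciprocal. After discarding at most half of the mass of $\Theta_2$, we can make the same choice for all $\theta\in\Theta_2$ in such a way that $\lambda(\theta)\in\OO$. Put $\Lambda:=\lambda(\Theta_2)\cup\{0,1\}$. Then $X$ is $(\Lambda,O(k))$-stable.

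We check the remaining hypotheses of Proposition \ref{stable}. We can write
$$ \lambda(\theta)=\frac{a_1\theta+a_2}{a_3\theta+a_4},\qquad a_1,\dots,a_4\in\OO, $$
where $\Delta:=a_1a_4-a_2a_3$ has valuation $O(k)$, as does $a_3\theta+a_4$ for $\theta\in\Theta_2$. Hence $\lambda$ changes distances in $\Theta_2$ by factors $K^{O(1)}$, and the bound on $\nu$ gives $h_i(\Lambda)\geq\kappa i-O(k)$ for $0\leq i\leq N$.

Next, \eqref{rect} and the bound on $\mu'$ give $h_i(U_{\theta_3})+h_i(X)\geq2\beta i-O(k)$. Put $Y:=\rho(\theta_3)X$, and apply \eqref{stack1} to the part of $Y$ in its most popular coset of $\p^i$. This gives
$$ h_N(U_{\theta_3}+Y)\geq h_i(U_{\theta_3})+h_N(Y)-h_i(Y). $$
Since $U_{\theta_3}\sim Y$, it follows that $h_i(U_{\theta_3})\leq h_i(X)+O(k)$. So $h_i(X)\geq\beta i-O(k)$.

If $c$ is small, Proposition \ref{stable} now applies with $O(k)$ in place of $k$. It provides a subfield $L$ that satisfies (ii) and (iii). Moreover, for each $\theta\in\Theta_2$ there is $x\in\OO_L$ with $v(\lambda(\theta)-x)\geq c_0N$. Let $g(x):=(a_4x-a_2)/(a_1-a_3x)$ be the inverse of $\lambda$. The element $a_1-a_3\lambda(\theta)=\Delta/(a_3\theta+a_4)$ has valuation $O(k)$, and hence so does $a_1-a_3x$. Therefore
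$$ v(\theta-g(x))\geq c_0N-O(k)>cN. $$
As $\nu(\Theta_2)\gtrsim1$, this proves (i).

\subsection{Proof of Theorem \ref{dim-thm}}

Let $c$ be the constant of Theorem \ref{proj-thm} with $\beta=\sigma$. We may assume that $c<\sigma$, and we take $\eps:=c$. By Frostman's lemma \cite{howroyd}, the set $E$ supports a compactly supported probability measure $\mu$ which gives each ball of radius $q^{-i}$ a mass $O_\mu(q^{-(2\sigma-c/2)i})$. After a dilation we may assume that $\mu$ is supported in $\OO\times\OO$. It is enough to consider $\theta\in\OO$, since exchanging the two coordinates replaces $\theta$ by $1/\theta$.

For all large $N$, the parameter $K:=q^{cN}$ and the measure $\mu$ satisfy the hypotheses of Theorem \ref{proj-thm}. Let $\Theta_N$ be the set of $\theta\in\OO$ for which a set $E_\theta$ as in that theorem exists. It is a union of cosets of $\p^N$. It cannot support a probability measure $\nu$ with $\nu(\theta+\p^i)\leq Kq^{-\kappa i}$ for all $\theta$ and $i$, because (ii) and (iii) would then give $\tau_F(\sigma)\geq\kappa$. By Frostman's lemma again, the $\kappa$-dimensional Hausdorff content of $\Theta_N$ is $O_F(q^{-cN})$. These bounds are summable, so the set of $\theta$ that lie in infinitely many $\Theta_N$ has dimension at most $\kappa$.

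Now let $\theta\in\OO$ satisfy $\dim\pi_\theta(E)<\sigma+c$, and let $N_0$ be so large that $\sum_{N\geq N_0}q^{-cN}<1$. We can cover $\pi_\theta(E)$ by balls of radii $q^{-N}$ with $N\geq N_0$, using at most $q^{(\sigma+c)N}$ balls of radius $q^{-N}$. For some $N\geq N_0$, the preimage under $\pi_\theta$ of the balls of that radius has $\mu$-measure at least $q^{-cN}$. So $\theta\in\Theta_N$. As $N_0$ can be arbitrarily large, the theorem follows.

\section{Special cases}\label{special-sec}

\subsection{Extensions of $\Q_p$}

The statement of \cite[Theorem 1]{sg} does not assume that $0,1\in A$. We now put Theorem \ref{gen-thm} into that form.

\begin{corollary}[Homogeneous bounded generation]\label{sg-cor}
For every $0<\kappa\leq1$ there is an integer $C'$ with the following property. Let $F$ be any non-archimedean local field, and let $A\subset\OO$ satisfy $|A|_N\geq q^{\kappa N}$ for some $N\geq\max(2/\kappa,w)$. Then there are a subfield $L$ of index at most $2/\kappa$, an element $a\in\p$ and an integer $N'$ such that
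$$ v(a)+N\leq N'\leq C'N,\qquad a\OO_L\subset\gen A{C'}+\p^{N'}. $$
\end{corollary}

\begin{proof}
Let $b\in A$ have the least valuation, and choose $z\in A-A$ with $v(z)<N$. Then $v(b)<N$ as well. Apply Theorem \ref{gen-thm} with $\eps=1/4$ to $A':=b^{-1}A\cup\{0\}$, and write $L\cap\p^{\lceil n/4\rceil}=y\OO_L$. We have $0<v(y)\leq n/4+2/\kappa\leq n/2$.

Each element of $\gen{A'}C$ is a signed sum of at most $2C$ elements of $b^{-C}A^C$. Multiplication by $x:=zb^{2C-1}$ turns each term into a difference of two elements of $A^{2C}$. Hence $x\gen{A'}C\subset\gen A{2C}$, and so $xb^{2C}\gen{A'}C\subset\gen A{4C}$. The claim follows with $a:=xb^{2C}y$ and $N':=n+v(xb^{2C})\leq5CN$, except that the two occurrences of $C'$ are $5C$ and $4C$. To make them equal, note that $q^{\kappa N}\leq|A|_N\leq q^{N-v(b)}$, so $v(b)\leq(1-\kappa)N$. Multiplying further by $b^{l}$ with $l:=\lceil C/\kappa\rceil$ therefore gives the claim with $C':=4C+l$.
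\end{proof}

For $F\supset\Q_p$, the bound on the index says that $|\OO_L/p\OO_L|\geq|\OO/p\OO|^{\kappa/2}$. So Corollary \ref{sg-cor} contains \cite[Theorem 1]{sg}. The number of operations, the final scale and the thickness $N'-v(a)$ are now controlled independently of $F$. The threshold for $N$ involves the ramification of $F$, but not its residue degree.

This threshold cannot be dropped. Let $\ell\neq p$ be a large prime, let $F=\Q_p(t)$ with $t^\ell=p$, and let $A=\Z_p[t^2]$. Here $w=\ell$, and the only subfield of index less than $\ell$ is $F$ itself. The set $A$ is a ring with $|A|_N\geq q^{N/2}$ for all $N$, and it has no element of odd valuation less than $\ell$. So an inclusion $a\OO\subset A+\p^{N'}$ with $N'\leq\ell$ forces $N'-v(a)\leq1$. Thus the conclusion of the corollary fails for $2\leq N\leq w/C'$. In the same way, \cite[Theorem 1]{sg} fails if the lower bound on $N$ is not allowed to depend on the field. This answers both parts of \cite[Question 5]{sg}. We do not know whether $w$ is also the correct threshold, up to a constant factor, for wildly ramified fields.

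\subsection{Laurent series fields}

Let $F=\F_q((t))$. Then $w=0$, and $\F_q((t^D))$ is a subfield of index $D$ for every $D\geq1$. By Theorem \ref{ring-thm} and the remark after it, the Katz--Tao ring conjecture for sets of dimension $0<\sigma<1$ holds in $F$ if and only if $1/\sigma\notin\Z$. Theorem \ref{dim-thm} takes the following form.

\begin{theorem}[Projections in positive characteristic]\label{thomae}
Let $0<\sigma<1$, and let $E\subset\F_q((t))^2$ be a Borel set with $\dim E\geq2\sigma$. Then
$$ \dim\{\theta:\dim\pi_\theta(E)\leq\sigma\}\leq\begin{cases}1/D&\text{if $\sigma=r/D$ in lowest terms},\\0&\text{if $\sigma$ is irrational},\end{cases} $$
and this is best possible.
\end{theorem}

Over $\R$ the corresponding set always has dimension zero \cite{b10}. We close with the analogue of the problem of Erd\H{o}s and Volkmann.

\begin{corollary}[Dimensions of Borel subrings]
The Hausdorff dimensions of the Borel subrings of $\F_q((t))$ are exactly the numbers $0,1,\frac12,\frac13,\dots$.
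\end{corollary}

\begin{proof}
The rings $\F_q$ and $\F_q((t^D))$ realise these values. Conversely, let $S$ be a Borel subring of dimension $0<\sigma<1$. Then $\dim(S\times S)\geq2\sigma$, and $\pi_\theta(S\times S)\subset S$ for all $\theta\in S$. By Theorem \ref{thomae}, the number $\sigma$ is a fraction $r/D$ in lowest terms with $\sigma\leq1/D$. Hence $r=1$.
\end{proof}

\end{document}
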